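\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\rmL}{\mathrm L}
\newcommand{\rmH}{\mathrm H}
\newcommand{\rmC}{\mathrm C}
\newcommand{\rmD}{\mathrm D}
\newcommand{\ee}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ddt}{\frac{\mathrm d}{\mathrm dt}}
\newcommand{\eps}{\varepsilon}
\newcommand{\calE}{\mathcal E}
\newcommand{\calR}{\mathcal R}
\newcommand{\dK}{\mathrm d_K}
\newcommand{\rmax}{\max\nolimits_\rho}
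\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{A nonexistence result and failure of evolutionary
$\Gamma$-convergence for polyconvex gradient systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the $\rmL^2$ gradient flow
\[
 \partial_tU=\Div\rmD F(\nabla U),\qquad U(0)=U_0,
\]
on the torus of dimension $d\ge2$, where the density $F$ is strongly
polyconvex and of quadratic growth. We show that weak solutions need not
exist. For every $\alpha<1$ there is such a density, arbitrarily close in
$\rmC^{1,\alpha}$ to that of the heat equation, and a trigonometric
polynomial $U_0$ for which there is no weak solution on any time interval.
No energy inequality is imposed on the solutions. For a smooth strongly
polyconvex density, the same construction shows that the
energy-dissipation balance, the chain rule, and evolutionary
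$\Gamma$-convergence with well-prepared data can all fail.
\end{abstract}

\section{Introduction}\label{se:Intro}

The purpose of this paper is to decide whether the initial-value problem
\begin{equation}\label{eq:GF}
 \partial_tU=\Div\rmD F(\nabla U)\quad\text{in }(0,T)\times\TT^d,
 \qquad U(0)=U_0,
\end{equation}
for an $\R^m$-valued function $U$ is solvable whenever the density
$F\in\rmC^1(\R^{m\times d})$ is polyconvex, coercive, and of quadratic
growth. This is the gradient flow for the energy and the dissipation
potential
\[
 \calE(U)=\int_{\TT^d}F(\nabla U)\dd x,\qquad
 \Psi(v)=\frac12\int_{\TT^d}|v|^2\dd x .
\]
By the theory of \textsc{Morrey} \cite{Mor52} and \textsc{Ball}
\cite{Bal77}, the stationary problem is solvable, and so is every step of
\textsc{De Giorgi}'s minimization scheme. The difficulty is the passage to
continuous time.

The abstract theory for nonconvex energies, developed in
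\cite{RosSav06,MRS13} and extended to perturbed gradient systems by
\textsc{Bacho}, \textsc{Emmrich}, and \textsc{Mielke} \cite{BEM19},
performs this passage under two further hypotheses: a chain rule and a
closedness property of the subdifferential. In \cite[Sec.\,4.1]{BEM19} they
are verified for convex densities, and polyconvexity is named as a possible
weakening. Solutions of \eqref{eq:GF} are known to exist under additional
structure, for instance for strictly quasimonotone $\rmD F$ \cite{Hun01},
for special densities \cite{ESG05,TanZha07}, and for convex functionals
$\calE$ \cite{BDDMS20}. In the last paper, convexity of $\calE$ is also
shown to be necessary for solving an evolutionary variational inequality,
which is a stronger requirement than \eqref{eq:GF}.

The closest negative results come from convex integration.
\textsc{M\"uller}, \textsc{Rieger}, and \textsc{\v Sver\'ak} \cite{MRS05}
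constructed nowhere smooth solutions of forced quasiconvex flows.
\textsc{Yan} \cite{Yan20} and \textsc{Guo}, \textsc{Kim}, and \textsc{Yan}
\cite{GKY26} obtained infinitely many \textsc{Lipschitz} solutions of
unforced polyconvex flows. These results show that there can be too many
solutions. Whether there is always at least one has, to our knowledge,
remained open, both for polyconvex and for quasiconvex densities.

Our main result, Theorem \ref{th:Main}, answers this question in the
negative. The density is strongly polyconvex, depends on $\nabla U$ only,
and is a small perturbation of $\frac12|\nabla U|^2$ in $\rmC^{1,\alpha}$.
The initial datum is analytic. Nevertheless \eqref{eq:GF} has no weak
solution, however small $T$ is. In particular, no approximation scheme can
produce one.

The mechanism is as follows. The unknown consists of a part $u$ and of
three \emph{markers}, which nearly solve the heat equation. Their gradients
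tell the density $F$ the time, the position, and the value of a real number
$z$, the \emph{memory}, which is $0$ initially. The time axis contains
infinitely many \emph{stages} accumulating at $t=0$. In each stage, $u$ is
driven along a curve of critical points of a polyconvex energy. This curve
has finite length in $\rmL^2$, and along it the frequency of $u$ tends to
infinity while $|\nabla u|$ stays constant. If $z\neq0$, then $u$ turns
back at a finite frequency and $z$ is unchanged. If $z=0$, then $u$ reaches
the endpoint $u=0$, and the collapse of $\nabla u$ pushes $z$ away from
$0$. Thus the memory changes in a stage exactly if it has changed in no
earlier stage. As there is no first stage, this is contradictory. The main
work is to enforce this behavior on \emph{all} weak solutions.

Several ingredients have precedents. The logical pattern is that of
\textsc{Yablo}'s paradox \cite{Yab93}. Plane waves in finitely many
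directions were used by \textsc{\v Sver\'ak} \cite{Sve92,Sve95}, in
particular to find oscillating periodic solutions of elliptic systems.
Passing a solution from one \textsc{Fourier} mode to the next is familiar
from counterexamples to unique continuation, see \textsc{Miller}
\cite{Mil74}. Designing an equation so that it runs a prescribed program is
in the spirit of \textsc{Tao} \cite{Tao16}.

Section \ref{se:Main} contains the statement and the full proof of the
nonexistence result. In Section \ref{se:EGC} we use a single stage to
obtain a smooth density for which the conclusions of both abstract theorems
of \cite{BEM19}, on the energy-dissipation balance and on evolutionary
$\Gamma$-convergence, are false. Two auxiliary inequalities are proved in
the Appendix.

\section{The main nonexistence result}\label{se:Main}

\subsection{Preliminaries and notation}

The torus $\TT^d=(\R/2\pi\ZZ)^d$ carries the normalized measure, and
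$\|\cdot\|$ is the $\rmL^2$ norm. We identify $\CC$ with $\R^2$. Dots and
colons denote real scalar products, and $\rmD$ is the real derivative.
Vectors in $\R^2$ are regarded as vectors in $\R^d$ by adding zeros.

A \emph{null form} is a linear combination of the $2\times2$ minors of a
real matrix. We call $F\in\rmC^1$ \emph{strongly polyconvex} if there is
$c>0$ such that for every $Y$ there is a null form $N$ with
\begin{equation}\label{eq:spc}
 F(Y+X)\ge F(Y)+\rmD F(Y):X-N(X)+c|X|^2\quad\text{for all }X.
\end{equation}
Then $F-c|\cdot|^2$ is a supremum of affine functions of the minors, so it
is polyconvex in the sense of \cite{Bal77}. In particular $F$ is strongly
quasiconvex. If the coefficients of a null form $N_x$ are $\rmC^1$
functions of $x\in\TT^d$, the divergence structure of the minors gives
\begin{equation}\label{eq:null}
 \Big|\int_{\TT^d}N_x(\nabla\phi)\dd x\Big|\le C\|\phi\|\,\|\nabla\phi\|
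 \quad\text{for all }\phi\in\rmH^1 .
\end{equation}

Let $|\rmD F(Y)|\le C(1+|Y|)$. A \emph{weak solution} of \eqref{eq:GF} is a
function $U\in\rmL^2(0,T;\rmH^1)\cap\rmC([0,T];\rmL^2)$ with $U(0)=U_0$
that solves the system in the sense of distributions. Its mean value is
constant in time, and $\partial_tU\in\rmL^2(0,T;\rmH^{-1})$. If $\bar U$
lies in the same class and $\partial_t\bar U=\Div\Xi$ with $\Xi\in\rmL^2$,
then
\begin{equation}\label{eq:test}
 \frac12\ddt\|U-\bar U\|^2
 =-\int_{\TT^d}\big(\rmD F(\nabla U)-\Xi\big):\nabla(U-\bar U)\dd x
 \quad\text{for a.a.\ }t.
\end{equation}
The same identity holds for any group of components of $U$.

\subsection{Statement of the nonexistence result}

\begin{thm}[Main nonexistence result]\label{th:Main}
Let $d\ge2$, $m\ge42$, $\alpha\in(0,1)$, and $\eps_*>0$. There are a
function $f:\R^{m\times d}\to\R$ with
$\|f\|_{\rmC^{1,\alpha}(\R^{m\times d})}\le\eps_*$ and a trigonometric
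polynomial $U_0:\TT^d\to\R^m$ such that
\[
 F(Y)=\tfrac12|Y|^2+f(Y)
\]
is strongly polyconvex and, for every $T>0$, problem \eqref{eq:GF} has no
weak solution.
\end{thm}

\begin{rem}\mbox{}
\begin{itemize}
\item[$i)$] The range of $\alpha$ is optimal. If $\rmD f$ has
\textsc{Lipschitz} constant less than $1$, then $F$ is convex and
\eqref{eq:GF} is well posed.
\item[$ii)$] Since $\rmD f$ is bounded, the theory of the linear heat
equation shows that every distributional solution of the initial-value
problem with $\nabla U\in\rmL^1$ is a weak solution. Hence there is no such
solution either.
\item[$iii)$] On the functions with mean zero in $\rmL^2$, the energy
$\calE$ is lower semicontinuous, bounded below, and has compact sublevels.
After adding a constant, it meets every assumption of the existence theorem
in \cite{BEM19} other than the chain rule and the closedness of the
subdifferential.
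\end{itemize}
\end{rem}

Further components can be made to solve the heat equation, so we take
$m=42$ and write
\[
 U=(u,w),\qquad u\in\CC^{12},\qquad w=(w^1,w^2,w^3)\in(\CC^3)^3 .
\]
Accordingly, matrices are split as $Y=(A,B)$ with $B=(B^1,B^2,B^3)$, and
increments as $X=(X_A,X_B)$. Sections \ref{su:Curve} and \ref{su:Valley}
concern $u$ alone. The density $F$ is assembled in Sections
\ref{su:Markers} and \ref{su:Stages}, and its flow is analyzed in Sections
\ref{su:Explicit} and \ref{su:Proof}.

\subsection{A curve of oscillating gradients}\label{su:Curve}

Define wave vectors by $k_0^+=(1,0)$, $k_0^-=(0,1)$, and
$k_{j+1}^\pm=k_j^+\pm k_j^-$. Then
\begin{equation}\label{eq:k}
 k_{j+2}^\pm=2k_j^\pm,\qquad |k_j^\pm|^2=2^j .
\end{equation}
Let $Z=\CC^{12}$ with coordinates $\zeta_j^\pm$, where $j$ is read modulo
$6$. We group the coordinates into four \emph{blocks}
$\zeta^1,\dots,\zeta^4\in\CC^3$ according to the sign and the parity of
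$j$. The direction $n_j^\pm=k_j^\pm/|k_j^\pm|$ depends only on the block,
and no two of the four directions are parallel.

A smooth function $a:\R\to[0,1]$ is called \emph{tame} if
$|a^{(k)}|\le C_k\,a\,(1+|\log a|)^{2k}$ on $\{a>0\}$ for all $k$. The usual
cut-off functions built from $\ee^{-1/t}$ are tame. By normalizing
$\exp(-1/(4-s^2))$, we obtain a tame function $a$ that is positive exactly
on $(-2,2)$ and satisfies $\sum_{j\in\ZZ}a(s-2j)^2=1$. For $s\ge3$ and
$x\in\TT^d$ define $\gamma(s,x)\in Z$ by
\[
 \gamma_j^\pm(s,x)=a(s-j)\,\ee^{\ii k_j^\pm\cdot x}
 \quad\text{for the integers $j$ with }|s-j|<2,
\]
all other coordinates being $0$. Every block of $\gamma(s,x)$ has norm $1$,
and $\gamma(s+6,x)=\gamma(s,8x)$. Hence the sets
\[
 \Sigma=\{\gamma(s,x):s\ge3,\ x\in\TT^d\}\qquad\text{and}\qquad
 K=\operatorname{conv}\Sigma
\]
are compact. We write $\dK=\dist(\cdot,K)$.

\begin{lem}\label{le:Sigma}
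The origin is an interior point of $K$. Moreover, for $l=1,\dots,4$ there
is a smooth map $\varphi_l:Z\to\CC^3$, bounded with all its derivatives and
independent of $\zeta^l$, such that $\sigma^l=\varphi_l(\sigma)$ for all
$\sigma\in\Sigma$.
\end{lem}

\begin{proof}
The vectors $k_j^\pm$ and their negatives are all distinct. So a nonzero
linear functional applied to $\gamma(s,\cdot)$ gives, for suitable $s$, a
nonzero trigonometric polynomial with mean zero. The functional is
therefore positive somewhere on $\Sigma$, which proves the first claim.

Now let $\sigma=\gamma(s,x)$ and $|s-j|<1$. Then $\sigma_{j+3}^\pm=0$ and
\[
 \sigma_i^+=\ee^{\ii k_{i+1}^-\cdot x}\,\sigma_i^-\qquad\text{for }|i-j|\le2 .
\]
By \eqref{eq:k}, the phase factor is a power of
$\sigma_{j-1}^-/|\sigma_{j-1}^-|$ if $i-j$ is even, and a power of
$\sigma_j^-/|\sigma_j^-|$ if $i-j$ is odd. The exponent is $1$, $2$, or $4$
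and depends only on $i-j$. In both cases the factor is determined by a
block whose parity differs from that of $i$. Solving for $\sigma_i^+$ or
$\sigma_i^-$, we express $\sigma^l$ through the other three blocks. The
formula is smooth on the open set $O_j\subset\CC^9$ where all coordinates of
these three blocks with index $j-1$, $j$, or $j+1$ are nonzero. The
projection of $\gamma(s,x)$ lies in $O_j$ exactly if $|s-j|<1$ modulo $6$.
Thus the six sets $O_j$ cover the projection of $\Sigma$, and a compactly
supported partition of unity gives $\varphi_l$.
\end{proof}

Put $v_l(\zeta)=1-|\zeta^l|^2$ and $v=\sum_lv_l=4-|\zeta|^2$. For a small
$\eps_0>0$ let $h_1\in\rmC_c^\infty(Z)$ be a function with
\[
 h_1(\zeta)=-\sum_{l\ne l'}v_lv_{l'}
 +\eps_0\sum_l|\zeta^l-\varphi_l(\zeta)|^2\qquad\text{for }|\zeta|\le3,
\]
and define quadratic forms on $Z$ by
\[
 N_\sigma(\xi)=4\sum_{l\ne l'}(\sigma^l\cdot\xi^l)(\sigma^{l'}\cdot\xi^{l'})
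 +2\eps_0\sum_l\xi^l\cdot\rmD\varphi_l(\sigma)\xi .
\]
Each $N_\sigma$ contains only products of coordinates from \emph{different}
blocks. This will allow us to replace it by a null form.

\begin{lem}\label{le:Cap}
If $\eps_0$ is small, there are $c,C>0$ such that for all
$\sigma\in\Sigma$, $\xi\in Z$, and $\zeta\in K$:
\begin{itemize}
\item[$i)$] $h_1(\sigma)=0$, $\rmD h_1(\sigma)=0$, and
$\frac12\rmD^2h_1(\sigma)[\xi,\xi]+N_\sigma(\xi)\ge\eps_0|\xi|^2$;
\item[$ii)$] $N_\sigma(\xi)\ge c|\xi|^2-C\dK(\sigma+\xi)^2$;
\item[$iii)$] $\dist(\zeta,\Sigma)^2\le v(\zeta)$ and
$h_1(\zeta)\le-c\,v(\zeta)^2$. If $v(\zeta)\le\frac12$, then
$\rmD h_1(\zeta)\cdot\zeta\ge0$.
\end{itemize}
\end{lem}

\begin{proof}
Assertion $i)$ holds because $v_l$ and $\zeta^l-\varphi_l(\zeta)$ vanish on
$\Sigma$, and the quadratic form in question equals
$\eps_0\sum_l(|\xi^l|^2+|\rmD\varphi_l(\sigma)\xi|^2)$. For the other
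assertions we use that
\begin{equation}\label{eq:four}
 0\le b_l\le C\sum_{l'\ne l}b_{l'}\ \text{ for all }l
 \quad\Longrightarrow\quad
 \sum_{l\ne l'}b_lb_{l'}\ge c\Big(\sum_lb_l\Big)^2 .
\end{equation}

$ii)$ Set $b_l=-\sigma^l\cdot\xi^l$ and $b=\sum_lb_l$. If
$\sigma+\xi\in\Sigma$, then $b_l=\frac12|\xi^l|^2$. Lemma \ref{le:Sigma}
then gives the hypothesis of \eqref{eq:four} and, by \textsc{Taylor}'s
formula, $|\xi^l-\rmD\varphi_l(\sigma)\xi|\le Cb$. As the $b_l$ are linear
in $\xi$, these conditions are convex in $\xi$. So they hold whenever
$\sigma+\xi\in K$. For such $\xi$ we get
$2\xi^l\cdot\rmD\varphi_l(\sigma)\xi\ge|\xi^l|^2-Cb^2$, and \eqref{eq:four}
yields $N_\sigma(\xi)\ge\eps_0|\xi|^2$ if $\eps_0$ is small. The general
case follows by projecting $\sigma+\xi$ onto $K$ and using \textsc{Young}'s
inequality.

$iii)$ Write $\zeta$ as the barycenter of a probability measure on
$\Sigma$. Then $v_l$ is the variance of the $l$-th block and $v$ is the
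total variance. Hence $\dist(\zeta,\Sigma)^2\le v$. Lemma \ref{le:Sigma}
gives $v_l\le C\sum_{l'\ne l}v_{l'}$, and \textsc{Taylor} expansion at
$\zeta$ gives $|\zeta^l-\varphi_l(\zeta)|\le Cv$. Therefore
$h_1\le-cv^2+C\eps_0v^2$ by \eqref{eq:four}, and
\[
 \rmD h_1(\zeta)\cdot\zeta\ge4\sum_{l\ne l'}|\zeta^l|^2v_{l'}-C\eps_0v .
\]
Both remaining claims follow for small $\eps_0$.
\end{proof}

\subsection{A polyconvex density with a flat valley}\label{su:Valley}

Let $\iota:Z\to\CC^{12\times d}$ be the isometry for which $\iota\zeta$ has
the rows $\zeta_j^\pm n_j^\pm$. Let $\iota^*$ be its adjoint and
$A^\perp=A-\iota\iota^*A$. Each field $\iota\gamma(s,\cdot)$ is the
gradient of a trigonometric polynomial of size $O(2^{-s/2})$. The next
result makes all these functions critical points of one energy.

\begin{pro}\label{pr:W}
There are $g\in\rmC^{1,1}(Z)$, constant outside a ball, null forms
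$\widehat N_\sigma$ depending smoothly on $\sigma\in Z$, and constants
$c_0,r_1\in(0,\frac12)$ such that $W(A)=\frac12|A|^2+g(\iota^*A)$ has the
following properties.
\begin{enumerate}[label=\textup{(2.W\alph*)},leftmargin=4em]
\item\label{W.a} \textbf{Polyconvexity.} $W$ satisfies \eqref{eq:spc} with
$c=c_0$. At $\iota\sigma$, $\sigma\in\Sigma$, one may take
$N=\frac12\widehat N_\sigma$.
\item\label{W.b} \textbf{Flat valley.} $W=0$ and $\rmD W=0$ on
$\iota\Sigma$, while $W(0)<0$.
\item\label{W.c} \textbf{Monotonicity at the valley.}
$\rmD W(\iota\sigma+X):X\ge c_0|X|^2-\widehat N_\sigma(X)$ for all
$\sigma\in\Sigma$ and all $X$.
\item\label{W.d} \textbf{Monotonicity at the origin.} $\rmD W(A):A\ge0$ for
all $A$, and $\rmD W(A):A\ge c_0|\iota^*A|^2$ if $|\iota^*A|\le r_1$.
\end{enumerate}
If \ref{W.d} is dropped, $g$ can be chosen in $\rmC^\infty(Z)$.
\end{pro}

\begin{proof}
Let $\rho>0$ be small. In Steps 1--3 the constants $c,C,r_0$ do not depend
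on $\rho$.

\emph{Step 1: Gluing $h_1$ to a convex function.}
Let $|\cdot|_\rho$ be a smooth convex function with $|t|_\rho=|t|$ for
$|t|\ge\rho^2$, and put $\rmax(t,t')=\frac12(t+t'+|t-t'|_\rho)$. For
$b\in[0,1]$ the function
\[
 \psi_b(\zeta)=\rmax\big(\tfrac12(\dK(\zeta)-b)_+^2,\ |\zeta|^2-20\big)
\]
is convex, nonnegative, and $\rmC^{1,1}$. It vanishes exactly on
$\{\dK\le b\}$ and equals $|\zeta|^2-20$ for large $\zeta$. Take
$b=\rho^2/3$, mollify $\psi_b$ with an even kernel of radius $b$, and
multiply by any sufficiently large constant. This gives a smooth convex
$\psi\ge0$ with
\begin{equation}\label{eq:psi}
 \psi=0\ \text{ on }K,\qquad
 \psi\ge\rho^{-1}(1+\dK^2)\ \text{ on }\{\dK\ge\rho^2\}.
\end{equation}
Define
\[
 h_2=-\rho v-2\rho^2+\psi,\qquad \tilde h_1=\max(h_1,h_2-\rho^2),\qquad
 h=\rmax(h_1,h_2)=\rmax(\tilde h_1,h_2).
\]
The function $h_2-\rho|\cdot|^2$ is convex. We have
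$\rmD h=\lambda_1\rmD h_1+\lambda_2\rmD h_2$ with $\lambda_i\ge0$ and
$\lambda_1+\lambda_2=1$. Here $\lambda_1>0$ only on
$\mathcal A=\{h_1>h_2-\rho^2\}$, and $\lambda_2>0$ only where
$h_2>h_1-\rho^2$. In particular $\Sigma\subset\mathcal A$ and $h=h_1$ near
$\Sigma$.

Let $\zeta\in\mathcal A$. Since $h_1$ is bounded, \eqref{eq:psi} forces
$\dK(\zeta)<\rho^2$. At the nearest point of $K$, Lemma
\ref{le:Cap}\,$iii)$ then gives $cv^2\le\rho v+C\rho^2$, so $v\le C\rho$.
Consequently,
\begin{equation}\label{eq:active}
 \dK<\rho^2,\qquad v\le C\rho,\qquad
 \dist(\cdot,\Sigma)+|h_1|+|\rmD h_1|\le C\sqrt\rho\qquad\text{on }\mathcal A .
\end{equation}
In particular $h=h_2$ near $0$, and $h(0)<0$.

\emph{Step 2: The supporting inequality.}
By Lemma \ref{le:Cap}\,$i)$ there is $r_0>0$ such that $h_1+N_\sigma$ is
uniformly convex on the ball of radius $2r_0$ about $\sigma$, uniformly in
$\sigma\in\Sigma$. Let $\zeta\in\mathcal A$ and let $\sigma$ be a nearest
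point of $\Sigma$. We claim that
\begin{equation}\label{eq:h1}
 \tilde h_1(\zeta+\xi)\ge h_1(\zeta)+\rmD h_1(\zeta)\cdot\xi
 -N_\sigma(\xi)+c|\xi|^2\quad\text{for all }\xi\in Z .
\end{equation}
For $|\xi|\le r_0$ this follows from the uniform convexity. For $|\xi|>r_0$
we use $\tilde h_1\ge\psi-6\rho$ and $\dK^2\le\rho^4+\rho\psi$. With
$\xi'=\xi+\zeta-\sigma$, Lemma \ref{le:Cap}\,$ii)$ gives
\[
 \tilde h_1(\zeta+\xi)+N_\sigma(\xi')\ge c|\xi'|^2-7\rho .
\]
By \eqref{eq:active} this differs from \eqref{eq:h1} by terms of size
$C\sqrt\rho\,(1+|\xi|)$, which are absorbed for small $\rho$. Since $\rmax$
is convex, we conclude that for all $\zeta,\xi\in Z$
\begin{equation}\label{eq:h.pc}
 h(\zeta+\xi)\ge h(\zeta)+\rmD h(\zeta)\cdot\xi
 -\lambda_1(\zeta)N_\sigma(\xi)+\rho|\xi|^2,
\end{equation}
where $\sigma\in\Sigma$ is nearest to $\zeta$.

\emph{Step 3: Monotonicity at $\Sigma$.}
Let $\sigma\in\Sigma$ and $\zeta=\sigma+\xi$ be arbitrary. We show
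\begin{equation}\label{eq:h.mon}
 \rmD h(\zeta)\cdot\xi+2N_\sigma(\xi)\ge c|\xi|^2 .
\end{equation}
It suffices to prove this with $h_i$ in place of $h$ whenever
$\lambda_i(\zeta)>0$. For $i=1$ it follows from the uniform convexity if
$|\xi|\le r_0$, and from \eqref{eq:active} and Lemma \ref{le:Cap}\,$ii)$ if
$|\xi|>r_0$. For $i=2$, convexity gives
$\rmD h_2(\zeta)\cdot\xi\ge h_2(\zeta)+2\rho^2$. If $\dK(\zeta)\ge\rho^2$,
we conclude by \eqref{eq:psi} and Lemma \ref{le:Cap}\,$ii)$. Otherwise we
note that $\lambda_2(\zeta)>0$ and \eqref{eq:h1}, applied at $\sigma$, give
$h_2(\zeta)+\rho^2\ge\tilde h_1(\zeta)\ge-N_\sigma(\xi)$. Hence
\[
 \rmD h_2(\zeta)\cdot\xi+2N_\sigma(\xi)\ge\rho^2+N_\sigma(\xi)
 \ge\rho^2-C\rho^4+c|\xi|^2 .
\]
This proves \eqref{eq:h.mon}. From now on $\rho$ is fixed.

\emph{Step 4: Monotonicity at $0$.}
On $K$ we have $\rmD h_2(\zeta)\cdot\zeta=2\rho|\zeta|^2$. By
\eqref{eq:active} and Lemma \ref{le:Cap}\,$iii)$ it follows that
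$\rmD h(\zeta)\cdot\zeta\ge0$ on $K$, with value $2\rho|\zeta|^2$ on a small
ball $\{|\zeta|\le r_1\}\subset K$. As $\rmD^2h$ is bounded, we get
$\rmD h(\zeta)\cdot\zeta\ge-C\dK(1+\dK)$ on $Z$. If $\zeta'$ is the point of
$K$ nearest to $\zeta$, then $(\zeta-\zeta')\cdot\zeta\ge\dK^2+r_1\dK$. The
second entry in the definition of $\psi_0$ matters only for $|\zeta|>4$.
Therefore $\rmD\psi_0(\zeta)\cdot\zeta\ge c\,\dK(1+\dK)$.

Thus we achieve $\rmD h(\zeta)\cdot\zeta\ge0$ on $Z$ by adding a large
multiple of $\psi_0$ to $h$. Since $\psi_0$ is convex and attains its
minimum $0$ on $K$, this preserves \eqref{eq:h.pc}, \eqref{eq:h.mon}, and
the values of $h$ and $\rmD h$ on $K$. For the smooth version we omit this
step.

\emph{Step 5: Passage to matrices.}
Outside a ball, $h=\Lambda|\zeta|^2+\text{const}$. By enlarging $\psi$ we
can make $\Lambda$ as large as we wish without changing the constants in
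\eqref{eq:h.pc} and \eqref{eq:h.mon}. Set
\[
 W(A)=\frac1{2\Lambda}\big(h(\iota^*A)+\Lambda|A^\perp|^2\big).
\]
If $b,b'\in\R^d$ are real rows of $X$ from different blocks, with
directions $n,n'$, then
\[
 b_1b_2'-b_2b_1'=(n_1n_2'-n_2n_1')\,(b\cdot n)(b'\cdot n')+O(|X^\perp||X|),
\]
and $n_1n_2'-n_2n_1'\ne0$. Hence
$N_\sigma(\iota^*X)=N_\sigma'(X)+O(|X^\perp||X|)$ with null forms
$N_\sigma'$ that depend smoothly on $\sigma$. For large $\Lambda$ the error
is absorbed by $\rho|\iota^*X|^2+\Lambda|X^\perp|^2$. All claims follow with
$\widehat N_\sigma=N_\sigma'/\Lambda$.
\end{proof}

\subsection{Markers and rest states}\label{su:Markers}

The vectors $q_1=(1,2)$, $q_2=(2,1)$, $q_3=(2,-1)$ have squared length $5$,
are pairwise independent, and generate $\ZZ^2$. Put
\[
 \Phi(x)=\big(\ee^{\ii q_l\cdot x}\big)_{l=1,2,3},\qquad
 \Phi_{\tau,y}=\ee^{-5\tau}\Phi(\cdot+y)\quad(\tau\in\R,\ y\in\TT^2).
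\]
The map $(\tau,y)\mapsto\nabla\Phi_{\tau,y}(0)$ embeds $\R\times\TT^2$ as a
cone $\mathcal M\subset\CC^{3\times d}$. We fix smooth, compactly supported
maps $\mathsf t$, $\mathsf b=(\mathsf b_1,\mathsf b_2)$, and $P$ on
$\CC^{3\times d}$ with $|\mathsf t|\le1$ and $|\mathsf b_i|\le1$, such that
near the part $|\tau|\le\frac12$ of $\mathcal M$
\[
 \mathsf t(B)=-\tfrac1{10}\log\tfrac{|B|^2}{15},\qquad
 \mathsf b(B)=(\ee^{\ii y_1},\ee^{\ii y_2}),\qquad
 P(B)=B-\nabla\Phi_{\tau,y}(0).
\]
Here $\nabla\Phi_{\tau,y}(0)$ is the point of $\mathcal M$ nearest to $B$.
For $\beta\in\CC^2$ and $k\in\ZZ^2$ let
$\beta^k=\beta_1^{k_1}\beta_2^{k_2}$, where negative powers mean powers of
the complex conjugate. At $B=\nabla\Phi_{\tau,y}(x)$ with
$|\tau|\le\frac12$ we then have
\begin{equation}\label{eq:read}
 \mathsf t=\tau,\qquad\mathsf b^k=\ee^{\ii k\cdot(x+y)},\qquad P=0,\qquad
 \rmD\mathsf t=-\frac B{\mu(\tau)}\quad\text{with }\mu(\tau)=75\,\ee^{-10\tau}.
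\end{equation}

The set of \emph{rest states} is
\[
 \calR=\big\{(0,\Phi_{\tau_1,y^1},\Phi_{\tau_2,y^2},\Phi_{\tau_3,y^3}):
 |\tau_i|\le\tfrac12,\ y^i\in\TT^2\big\}.
\]
We call $\tau=\tau_1$ the \emph{clock} and $z=\tau_2-\tau_3$ the
\emph{memory} of a rest state. The $\tau_i$ are determined by the norms
$\|\Phi_{\tau_i,y^i}\|=\sqrt3\,\ee^{-5\tau_i}$. A \emph{free motion} is a
curve in $\calR$ along which the $y^i$ are fixed and all $\tau_i$ increase
with unit speed. Free motions solve the heat equation. Our initial datum is
\[
 U_0=(0,\Phi,\Phi,\Phi).
\]

Let $t_n=8^{-n}$. The \emph{stages} are the intervals $I_n=[3t_n,4t_n]$,
$n\ge2$, so that $I_{n-1}$ comes after $I_n$. We fix the following objects,
in this order:
\begin{itemize}
\item an exponent $p<2$ with $p>\max\{1+\alpha,\,2d/(d+2)\}$;
\item $\omega\in\rmC_c^\infty(\R)$, zero on all $I_n$ and positive on all
$[t_n,2t_n]$;
\item $\chi\in\rmC_c^\infty(\{\zeta\in Z:|\zeta|<r_1\})$ with $\chi=1$ near
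$0$;
\item a number $\eps>0$ that is small compared with $c_0$;
\item a smooth, compactly supported map $\pi$ of $\CC^{12\times d}$ into
itself with $\pi(A)=A$ for $|A|\le3$ and $|\rmD^2\pi|\le\eps/8$;
\item a number $\eps_1>0$ that is small in terms of all of the above.
\end{itemize}
By \ref{W.d} we may assume
\begin{equation}\label{eq:chi}
 \eps_1|\rmD\chi(\iota^*A)\cdot\iota^*A|\le\rmD W(A):A\quad\text{for all }A.
\end{equation}
The following term will return every weak solution to $\calR$ between the
stages:
\[
 S(A,B)=\eps_1\Big(\big|\omega(\mathsf t(B^1))\,\pi(A)\big|^p
 +\sum_{i=1}^3|P(B^i)|^p\Big).
\]
By Lemma \ref{le:A1}, for small $\eps_1$ we have
$\|S\|_{\rmC^{1,\alpha}}\le\eps_*/2$, the function $S+\eps|\cdot|^2$ is
convex, and
\begin{equation}\label{eq:S}
 \rmD S(\nabla\bar U+X):X\ge\frac{\eps_1}2\Big(|\omega(\tau)X_A|^p
 +\sum_i|\rmD P(\nabla\bar w^i)X_{B^i}|^p\Big)-\eps|X|^2
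\end{equation}
for all $X$ and all $\bar U=(0,\bar w)\in\calR$ with clock $\tau$.

\subsection{Construction of the energy density}\label{su:Stages}

We now build one term $Q_n$ for each stage. It depends on a large integer
$J=J_n\ge3$ and a small amplitude $\delta=\delta_n$. We drop the index $n$
where possible.

The \emph{plateau} of the stage is $I_n'=[3t_n+t_n^3,\,4t_n-t_n^3]$. Choose
smooth functions $\vartheta,\theta,r:\R\to[0,1]$ with support in $I_n$ such
that $\vartheta=1$ near $I_n'$, $\theta=1$ near $\supp\vartheta$, $r=1$ near
$\supp\theta$, and $r$ is tame. Let $\ell\ge0$ be smooth with zero set
$I_n'$. For $\tau\in\R$ and $|z|\le2$ put
\[
 s(\tau,z)=J+\frac{\vartheta(\tau)}{z^2+\ell(\tau)}\in[J,\infty].
\]
This is the prescribed position of $u$ in the valley. It is infinite
exactly if $\tau\in I_n'$ and $z=0$. For $j\ge J-1$ define, with
$a(\infty)=0$, the smooth functions and constants
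\[
 a_j(\tau,z)=r(\tau)\,a\big(s(\tau,z)-j\big),\qquad\eta_j=\ee^{-j^2},\qquad
 \kappa_j=2^{-j}\frac{\partial_\tau a_j}{a_j+\eta_j}.
\]
For $\zeta\in Z$ and $|\beta_1|,|\beta_2|\le1$ we set
\begin{align*}
 H(\zeta,\tau,z,\beta)&=-\sum_{j,\pm}\kappa_j\Big[\tfrac12\big(|\zeta_j^\pm|^2-a_j^2\big)
   +\eta_j\big(\zeta_j^\pm\cdot\beta^{k_j^\pm}-a_j\big)\Big],\\
 L(\zeta,\tau,z,\beta)&=-(1-\theta)\sum_{j,\pm}a_j
   \big(\zeta_j^\pm\cdot\beta^{k_j^\pm}-\tfrac12a_j\big),\\
 G_1(\tau,z)&=2\sum_j2^{-j}(\partial_\tau a_j)^2,\qquad
 G_2(\tau,z)=2\sum_j2^{-j}\,\partial_\tau a_j\,\partial_za_j .
\end{align*}
The term $L$ will hold $u$ in place while $W$ is switched on and off, and
$H$ will move $u$. Since $s=J$ wherever $\theta<1$, the sum in $L$ is
finite. It is affine in $\zeta$ with $|\partial_\zeta L|\le2$.

\begin{lem}\label{le:H}
The functions $H,G_1,G_2$ are smooth. They vanish, as does $L$, if
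$\tau\in I_n'$ or $\tau\notin I_n$. As $J\to\infty$, the function $H$ tends
to $0$ with all derivatives, uniformly for bounded $\zeta$.
\end{lem}

\begin{proof}
Let $\partial^k$ stand for any derivative of order $k$ in $(\tau,z)$. The
constants below do not depend on $j$ and $J$. On $\{a_j>0\}$ we have
$(z^2+\ell)^{-1}\le Cj$. Indeed, this follows from $s<j+2$ where
$\vartheta=1$, and $\ell$ is bounded below on the rest of $I_n$. Thus
$|\partial^ks|\le C_kj^{k+1}$ there. Since $a$ and $r$ are tame,
\begin{equation}\label{eq:tame}
 |\partial^ka_j|\le C_k\,j^{2k}\,a_j\,(1+|\log a_j|)^{2k}.
\end{equation}
For $0<b\le1$ we have
$b(1+|\log b|)^{2k}\le C_k(b+\eta_j)(1+|\log\eta_j|)^{2k}$, as one sees by
treating $b\ge\eta_j$ and $b<\eta_j$ separately. So every quotient
$\partial^ka_j/(a_j+\eta_j)$ is bounded by a polynomial in $j$, whence
$|\partial^k\kappa_j|\le C_kj^{C_k}2^{-j}$. Derivatives in $\beta$ produce
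powers of $|k_j^\pm|=2^{j/2}$, which are compensated by $\eta_j$. Hence the
series converge with all derivatives, and their tails are small. Finally,
$\partial_\tau a_j=0$ and $\theta=1$ for $\tau\in I_n'$, while $a_j=0$ for
$\tau\notin I_n$.
\end{proof}

Moving $u$ exerts a force on the markers. To cancel its effect on the
memory, we define functions $V$ and $\nu$ of $(\tau,z)$ by
\begin{equation}\label{eq:V}
 \nu=\frac{\mu-\partial_\tau V}{\mu+\delta^2G_1},\qquad
 \partial_zV+\delta^2G_2\,\nu=0,\qquad V(\tau,0)=0 .
\end{equation}
This is the linear transport equation $\partial_zV-b\,\partial_\tau V=-b\mu$
with the smooth coefficient $b=\delta^2G_2/(\mu+\delta^2G_1)$, which
vanishes if $\tau\in I_n'$ or $\tau\notin I_n$. The method of
characteristics gives a smooth solution, with $V=0$ and $\nu=1$ for these
$\tau$. For fixed $n$ and $J$, the functions $V$ and $\nu-1$ are
$O(\delta^2)$ together with each of their derivatives. We take $\delta$ so
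small that $\frac12\le\nu\le2$.

Now define $Q_n=Q_n^0+Q_n^1$ by
\begin{equation}\label{eq:Q}
\begin{aligned}
 Q_n^0(A,B)&=\delta^2\theta(\tau)\,g(\zeta),\\
 Q_n^1(A,B)&=\eps_1\delta^2\theta(\tau)\sin(z/\delta)\,\chi(\zeta)
   +\delta^2(L+\nu H)(\hat\zeta,\tau,z,\beta)+V(\tau,z),
\end{aligned}
\end{equation}
where
\[
 \zeta=\iota^*A/\delta,\quad\hat\zeta=\iota^*\pi(A/\delta),\quad
 \tau=\mathsf t(B^1),\quad z=\mathsf t(B^2)-\mathsf t(B^3),\quad
 \beta=\mathsf b(B^1).
\]
The first term of $Q_n^1$ is the one that detects the collapse of
$\nabla u$. Both $Q_n$ and $\rmD Q_n$ vanish unless $\tau\in I_n$. For
$\tau\in I_n'$, the last two terms of $Q_n^1$ vanish with their
derivatives, and $\partial_{B^1}Q_n=0$.

If first $J_n$ is chosen large and then $\delta_n$ small, we have
\begin{equation}\label{eq:Qbounds}
 |Q_n^i|+|\rmD Q_n^i|\le C\delta_n,\qquad
 |\partial_A^2Q_n^0|\le C,\qquad
 |\rmD\partial_BQ_n^0|+|\rmD^2Q_n^1|\le\eps
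\end{equation}
almost everywhere, for $i=0,1$ and with $C$ \emph{independent of $n$}. To
see this, note that a factor $\delta^{-1}$ arises only from a derivative in
$A$ or from differentiating $\sin(z/\delta)$. In the second derivatives of
$Q_n^1$, the terms with two such factors are bounded by
$C\eps_1+2|\rmD^2\pi|+C\|H\|_{\rmC^2}$, where the norm is taken over the
bounded range of $\hat\zeta$. This is at most $\eps/2$ for small $\eps_1$
and large $J_n$. All remaining terms, and $\rmD\partial_BQ_n^0$, are at most
$C_n\delta_n$. In the first derivatives, the terms with one such factor are
at most $C\delta_n$, and all others are at most $C_n\delta_n^2$.

We let $\delta_n$ decrease to $0$. One more upper bound on $\delta_n$ will
be imposed in Lemma \ref{le:Reset}. The density of Theorem \ref{th:Main} is
\begin{equation}\label{eq:F}
 F(Y)=\tfrac12|Y|^2+S(Y)+Q(Y),\qquad Q=\sum_{n\ge2}Q_n .
\end{equation}
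The summands have disjoint supports. Hence the series converges in
$\rmC^1$, and the bounds on second derivatives in \eqref{eq:Qbounds} carry
over to the sums. By interpolation,
$\|Q\|_{\rmC^{1,\alpha}}\le C\delta_2^{1-\alpha}\le\eps_*/2$ if $\delta_2$
is small.

\begin{lem}\label{le:F}
The density $F$ is strongly polyconvex, and
\begin{equation}\label{eq:monB}
 \big(\partial_BF(A,B+X_B)-\partial_BF(A,B)\big):X_B\ge0
 \quad\text{for all }A,B,X_B .
\end{equation}
Given $Y=(A,B)$, let $\theta=\theta_n(\mathsf t(B^1))$ if
$\mathsf t(B^1)\in I_n$, and $\theta=0$ if $\mathsf t(B^1)$ lies in no
stage. If $\theta=0$, or if $A=\delta_n\iota\sigma$ with $\sigma\in\Sigma$,
then
\begin{equation}\label{eq:monF}
 \big(\rmD F(Y+X)-\rmD F(Y)\big):X\ge\tfrac{c_0}2|X|^2-\theta\widehat N_\sigma(X_A)
 \quad\text{for all }X,
\end{equation}
and \eqref{eq:spc} holds at $Y$ with $N(X)=\frac\theta2\widehat N_\sigma(X_A)$.
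\end{lem}

\begin{proof}
Freeze $B$ in $\sum_nQ_n^0$ at the base point and drop $S$ and
$\sum_nQ_n^1$. What remains of $F$ is the function
\[
 (A',B')\mapsto\tfrac{1-\theta}2|A'|^2+\theta\delta_n^2W(A'/\delta_n)+\tfrac12|B'|^2 .
\]
By \ref{W.a}--\ref{W.c} it satisfies all the asserted inequalities with
$c_0$ times the squared increment on the right-hand side. By
\eqref{eq:Qbounds} and the convexity of $S+\eps|\cdot|^2$, returning to $F$
costs at most $C\eps$ times the squared increment, with an absolute
constant $C$.
\end{proof}

\subsection{Explicit solutions and their uniqueness}\label{su:Explicit}

Fix $n$ and $y\in\TT^2$. Let $u_{\tau,z}$ be the function with mean zero
and
\[
 \nabla u_{\tau,z}(x)=\delta\,r(\tau)\,\iota\gamma\big(s(\tau,z),x+y\big)
\]
if $s(\tau,z)<\infty$, and let $u_{\tau,z}=0$ otherwise. In both cases
$u_{\tau,z}$ is the sum of the modes
\begin{equation}\label{eq:modes}
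 \frac{\delta\,a_j(\tau,z)}{\ii\,2^{j/2}}\,\ee^{\ii k_j^\pm\cdot(x+y)},
\end{equation}
each placed in its coordinate of $Z$. By \eqref{eq:tame} and
$|\nabla u_{\tau,z}|\le2\delta$, the map $(\tau,z,x)\mapsto u_{\tau,z}(x)$
is \textsc{Lipschitz} continuous.

\begin{lem}\label{le:Explicit}
On a compact time interval, let $\tau_2'=\tau_3'=1$, $z=\tau_2-\tau_3$, and
$\tau'=\nu(\tau,z)$. Assume that $|\tau|,|\tau_2|,|\tau_3|\le\frac12$, that
$\tau$ meets no stage other than $I_n$, and that $s(\tau,z)<\infty$
throughout. Then
\[
 \bar U=\big(u_{\tau,z},\Phi_{\tau,y},\Phi_{\tau_2,y^2},\Phi_{\tau_3,y^3}\big)
\]
is a smooth solution of the system in \eqref{eq:GF}, and it is the only weak
solution with its initial value. Its energy is
$\frac12\|\nabla\bar w\|^2+V(\tau,z)$.
\end{lem}

\begin{proof}
We compute $\rmD F$ at $(A,B)=\nabla\bar U(t,x)$. There $P(B^i)=0$ and
$\omega(\tau)\pi(A)=0$, so $S$ and $\rmD S$ vanish. Near this point we have
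$\hat\zeta=\zeta$ and $\beta=(\ee^{\ii\tilde y_1},\ee^{\ii\tilde y_2})$ for
some $\tilde y\in\TT^2$. With
$\tilde A=\delta r(\tau)\iota\gamma(J,\tilde y)$ we can write
\[
 \tfrac12|A|^2+Q_n=\theta\delta^2W(A/\delta)+\tfrac{1-\theta}2|A-\tilde A|^2
 +\eps_1\delta^2\theta\sin(z/\delta)\chi(\zeta)+\delta^2\nu H+V .
\]
The first three terms vanish at our point together with their first
derivatives. Indeed, $A\in\delta\iota\Sigma$ if $\theta>0$, $A=\tilde A$ if
$\theta<1$, and $\theta'=0$ if $\theta\in\{0,1\}$.

Consider $H$. If $a_j=0$, then $\kappa_j$ vanishes with its derivatives by
\eqref{eq:tame}. If $a_j>0$, then $\zeta_j^\pm=a_j\beta^{k_j^\pm}$ by
\eqref{eq:read}, so the bracket in $H$ and its derivative in $\tilde y$
vanish. Thus
\[
 H=0,\qquad\partial_{\tilde y}H=0,\qquad\partial_\tau H=G_1,\qquad
 \partial_zH=G_2,
\]
and $\partial_\zeta H$ is the sum of the modes
$-2^{-j}\partial_\tau a_j\,\beta^{k_j^\pm}$. By \eqref{eq:V}, the
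derivatives of $\delta^2\nu H+V$ in $\tau$ and $z$ are $\mu(1-\nu)$ and
$0$. Using \eqref{eq:read} we arrive at
\[
 \partial_AF=\delta\nu\,\iota\,\partial_\zeta H,\qquad
 \partial_{B^1}F=\nu B^1,\qquad\partial_{B^2}F=B^2,\qquad\partial_{B^3}F=B^3 .
\]
Comparison with \eqref{eq:modes} shows that
$\Div\partial_AF=\nu\,\partial_\tau u_{\tau,z}$. Moreover
$\Delta\Phi_{\tau,y}=\partial_\tau\Phi_{\tau,y}$. So $\bar U$ is a solution
and has the stated energy.

If $U$ is another weak solution, then \eqref{eq:test}, \eqref{eq:monF}, and
\eqref{eq:null} give
\[
 \ddt\|U-\bar U\|^2+c_0\|\nabla(U-\bar U)\|^2
 \le C\|U-\bar U\|\,\|\nabla(U-\bar U)\|,
\]
where $C$ depends on the maximum of $s$. Uniqueness follows from
\textsc{Gronwall}'s lemma.
\end{proof}

\subsection{Return to the rest states and completion of the proof}\label{su:Proof}

Suppose that $U=(u,w)$ is a weak solution of \eqref{eq:GF} for the density
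\eqref{eq:F} and the datum $U_0$. It has mean zero. Let $\bar U=(0,\bar w)$
be any free motion, with clock $\tau$. We use \eqref{eq:test} with
$\Xi=\nabla\bar U$, estimate $\rmD S$ by \eqref{eq:S}, and note that
$|\rmD Q(A,B)-\rmD Q(A,\bar B)|\le\eps|B-\bar B|$ by \eqref{eq:Qbounds}.
After absorbing the terms with $\|\nabla(U-\bar U)\|^2$, we obtain
\begin{multline}\label{eq:compare}
 \ddt\|U-\bar U\|^2+\eps_1\int_{\TT^d}\Big(|\omega(\tau)\nabla u|^p
 +\sum_i\big|\rmD P(\nabla\bar w^i)\nabla(w^i-\bar w^i)\big|^p\Big)\dd x\\
 \le C\|\rmD Q(\nabla u,\nabla\bar w)\|^2\le
 \begin{cases}C\delta_k^2&\text{if }\tau\in I_k,\\
 0&\text{if $\tau$ lies in no stage.}\end{cases}
\end{multline}
This holds outside a null set of times that does not depend on $\bar U$,
because it only requires the differentiability of $\|U\|^2$ and of $U$ in
$\rmH^{-1}$, with the derivatives given by the equation. Here and below,
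$c$ and $C$ are independent of $U$, of the stage, and of the amplitudes.

\begin{lem}\label{le:Reset}
The amplitudes $\delta_n$ can be chosen, independently of $U$ and $T$, so
that the following holds. If $n\ge2$ and $t_n^*:=\frac32t_n\le T$, then
$U(t_n^*)$ is a rest state with $|\tau_i-t_n^*|\le t_n/4$ for $i=1,2,3$.
\end{lem}

\begin{proof}
Apply \eqref{eq:compare} to the free motion $\ee^{-5t}U_0$. Up to time
$t_n^*$ its clock meets only the stages $I_k$ with $k>n$. Hence
\[
 \mathsf d(t):=\dist_{\rmL^2}(U(t),\calR)\le\|U(t)-\ee^{-5t}U_0\|\le C\delta_{n+1}
 \qquad\text{for }t\le t_n^* .
\]
Let $t\in[\frac54t_n,t_n^*]$, and let $\bar U$ be a free motion passing at
time $t$ through a point of $\calR$ nearest to $U(t)$. If $\delta_{n+1}$ is
small, the parameters of that point satisfy $|\tau_i-t|\le t_n/4$. In
particular, its clock lies in $[t_n,2t_n]$, where $\omega>0$ and the
right-hand side of \eqref{eq:compare} vanishes.

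By minimality, $w^i-\bar w^i$ is orthogonal to $\bar w^i$,
$\partial_1\bar w^i$, and $\partial_2\bar w^i$ at time $t$. We apply Lemma
\ref{le:A2} to $w^i-\bar w^i$ and the \textsc{Sobolev--Poincar\'e}
inequality to $u$. They bound the integral term in \eqref{eq:compare} from
below by $c_n\mathsf d(t)^p$, where $c_n>0$ does not depend on the
amplitudes.

The function $\mathsf d^2$ is absolutely continuous, since
$\mathsf d^2-\|U\|^2$ is a \textsc{Lipschitz} function of $U\in\rmH^{-1}$.
Moreover $\mathsf d^2\le\|U-\bar U\|^2$ near $t$, with equality at $t$.
Therefore
\[
 (\mathsf d^2)'\le-c_n\mathsf d^{\,p}\qquad\text{a.e.\ in }[\tfrac54t_n,t_n^*].
\]
As long as $\mathsf d>0$, this means
$(\mathsf d^{2-p})'\le-(1-\frac p2)c_n$. So $\mathsf d(t_n^*)=0$, provided
that $(C\delta_{n+1})^{2-p}\le(1-\frac p2)c_nt_n/4$.
\end{proof}

The density $F$ is now completely fixed. Let $z_n$ be the memory of
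$U(t_n^*)$. By Lemma \ref{le:Reset},
\begin{equation}\label{eq:zn}
 |z_n|\le t_n/2\to0\qquad\text{as }n\to\infty .
\end{equation}

\begin{lem}\label{le:Memory}
For all sufficiently large $n$ the following holds.
\begin{itemize}
\item[$i)$] If $z_n\ne0$, then $z_{n-1}=z_n$.
\item[$ii)$] If $z_n=0$, then $z_{n-1}\ne0$.
\end{itemize}
\end{lem}

\begin{proof}
We work on the interval $[t_n^*,t_{n-1}^*]=[\frac32t_n,12t_n]$. Let $\tau$
solve $\tau'=\nu(\tau,z_n)$, starting from the clock of $U(t_n^*)$. Since
$\frac12\le\nu\le2$ and $\nu=1$ outside $I_n$, we have
$|\tau(t)-t|\le2t_n$. So $\tau$ crosses $I_n$ and meets no other stage.

$i)$ If $z_n\ne0$, then $s(\tau,z_n)$ is finite. By Lemma
\ref{le:Explicit}, $U$ is the explicit solution on the whole interval, and
this solution conserves the memory.

$ii)$ Let $z_n=0$, and let $[t',t'']$ be the time interval in which
$\tau\in I_n'$. It has length $t_n-2t_n^3$, and $\tau'=1$ on it. By Lemma
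\ref{le:Explicit}, $U$ is the explicit solution on $[t_n^*,t')$. By
continuity in $\rmL^2$, $U(t')$ is a rest state with memory $0$. We
determine $U$ on $[t',t'']$ one group of components at a time.

\emph{The clock.} Let $\bar w^1=\Phi_{\tau,y}$ be the solution of the heat
equation starting from $w^1(t')$. Since $\tau\in I_n'$, we have
\[
 \partial_{B^1}F(A,\nabla\bar w^1,B^2,B^3)=\nabla\bar w^1
 \qquad\text{for all }A,B^2,B^3 .
\]
So \eqref{eq:test} for the component $w^1$ and \eqref{eq:monB} give
$w^1=\bar w^1$ on $[t',t'']$.

\emph{The component $u$.} Now $\mathsf t(\nabla w^1)\in I_n'$ almost
everywhere. At such points, with $\hat A=A/\delta$ and
$\zeta=\iota^*\hat A$, inequality \eqref{eq:chi} yields
\[
 \partial_AF:A=\delta^2\big(\rmD W(\hat A):\hat A
 +\eps_1\sin(z/\delta)\,\rmD\chi(\zeta)\cdot\zeta\big)\ge0,
\]
whatever the value of $z$. Thus $\|u\|$ is nonincreasing, and $u=0$ on
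$[t',t'']$.

\emph{The memory.} With $u$ and $w^1$ known, \eqref{eq:monB} shows that the
system for $(w^2,w^3)$ has at most one weak solution. Since $\chi(0)=1$,
formulas \eqref{eq:Q} and \eqref{eq:read} show that it is
$(\Phi_{\tau_2,y^2},\Phi_{\tau_3,y^3})$, where
\begin{equation}\label{eq:fire}
 \tau_2'=1-\frac{\eps_1\delta\cos(z/\delta)}{\mu(\tau_2)},\qquad
 \tau_3'=1+\frac{\eps_1\delta\cos(z/\delta)}{\mu(\tau_3)},\qquad z=\tau_2-\tau_3 .
\end{equation}
For large $n$ we have $|z|\le\delta$ on $[t',t'']$, so
$\cos(z/\delta)\ge\frac12$. Hence $U(t'')$ is a rest state whose memory
satisfies $|z|\ge c\,\delta_nt_n$.

After $t''$ we claim no uniqueness. Instead we compare $U$ with the free
motion $\bar U$ starting from $U(t'')$. Its clock leaves $I_n$ after a time
$t_n^3$ and meets no other stage before $t_{n-1}^*$. At time $t_{n-1}^*$,
estimate \eqref{eq:compare} and the bound on the memory give
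\[
 \|U-\bar U\|\le C\delta_nt_n^{3/2},\qquad
 \big|\,\|\bar w^2\|-\|\bar w^3\|\,\big|\ge c\,\delta_nt_n .
\]
For large $n$ it follows that $\|w^2(t_{n-1}^*)\|\ne\|w^3(t_{n-1}^*)\|$,
that is, $z_{n-1}\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:Main}]
The function $f=S+Q$ satisfies $\|f\|_{\rmC^{1,\alpha}}\le\eps_*$, and $F$
is strongly polyconvex by Lemma \ref{le:F}. Suppose that a weak solution
exists on some interval $[0,T]$. Then $z_n$ is defined for all large $n$.
In both cases of Lemma \ref{le:Memory} we have $z_{n-1}\ne0$. Hence
$z_n\neq0$ for all large $n$, and case $i)$ shows that the sequence $(z_n)$
is eventually equal to a nonzero constant. This contradicts \eqref{eq:zn}.
\end{proof}

\section{A counterexample to evolutionary $\Gamma$-convergence}\label{se:EGC}

\subsection{Statement of the result}

If $F$ is smooth and strongly polyconvex, then \eqref{eq:GF} is strongly
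parabolic, and smooth data have classical solutions for a short time. We
show that the variational theory still breaks down at a later time.

The existence theorem of \cite{BEM19} provides solutions satisfying the
energy-dissipation balance, which here reads
\begin{equation}\label{eq:EDB}
 \calE(U(t))+\int_0^t\|\partial_tU\|^2\dd t'=\calE(U(0))
 \qquad\text{for all }t\in[0,T].
\end{equation}
Evolutionary $\Gamma$-convergence in the sense of \cite[Sec.\,3]{BEM19}
means that solutions converge, along a subsequence, to a solution of the
limit system if the initial data are well prepared, that is, if they
converge together with their energies. We consider the constant family
$\calE^z=\calE$, $\Psi^z=\Psi$ and the data
\[
 U_0^z=(0,\Phi,\ee^{-5z}\Phi,\Phi),\qquad0\le z\le\tfrac14,
\]
which converge to $U_0$ in $\rmC^\infty$ as $z\to0$.

\begin{thm}[Smooth densities]\label{th:Smooth}
Let $d\ge2$ and $m=42$. There are times $0<T_*<T$ and a strongly polyconvex
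density $F=\frac12|\cdot|^2+f$, where $f$ is smooth and bounded with all
its derivatives, such that the following holds.
\begin{itemize}
\item[$i)$] For $z>0$ the datum $U_0^z$ has exactly one weak solution $U^z$
on $[0,T]$, and it is smooth. The $U^z$ are uniformly \textsc{Lipschitz}
continuous. As $z\to0$ they converge uniformly to a function that is not a
weak solution.
\item[$ii)$] The datum $U_0$ has exactly one weak solution $U$ on
$[0,T_*]$. It is \textsc{Lipschitz} continuous, smooth for $t<T_*$, and
\[
 \lim_{t\uparrow T_*}\calE(U(t))>\calE(U(T_*)).
\]
In particular, no weak solution on $[0,T]$ with datum $U_0$ satisfies
\eqref{eq:EDB}.
\end{itemize}
\end{thm}

Sequences of weak solutions with a limit that is not a solution were found
in \cite{Yan20} by convex integration. The solutions in $i)$ are instead
smooth and unique, and they satisfy \eqref{eq:EDB}. So no admissibility
condition can restore stability without discarding classical solutions.

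\subsection{Proof of Theorem \ref{th:Smooth}}

Take the smooth function $g$ from Proposition \ref{pr:W} and set
$F=\frac12|\cdot|^2+Q_2$, with a single stage and without $S$. By Lemma
\ref{le:H}, $Q_2$ is smooth and bounded with all its derivatives. Lemmas
\ref{le:F} and \ref{le:Explicit} remain valid, since their proofs use
neither \ref{W.d} nor \eqref{eq:chi}.

Let $T=\frac18$ and let $\tau^z$ solve $\tau'=\nu(\tau,z)$ with
$\tau(0)=0$. It crosses $I_2$ before time $T$ and depends smoothly on $z$.
For $0\le z\le\frac14$ put, with $y=0$,
\[
 U^z(t)=\big(u_{\tau^z(t),z},\ \Phi_{\tau^z(t),0},\ \Phi_{t+z,0},\ \Phi_{t,0}\big).
\]
This function is \textsc{Lipschitz} continuous in $(t,x,z)$. For $z>0$ it
is the unique weak solution by Lemma \ref{le:Explicit}, and $U^z\to U^0$
uniformly. While $\tau^0(t)\in I_2'$, the limit $U^0$ has $u=0$ and memory
$0$. As in \eqref{eq:fire} we find
\[
 \partial_{B^2}F(\nabla U^0)=\Big(1-\frac{\eps_1\delta}{\mu(t)}\Big)\nabla w^2,
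\]
whereas $\partial_tw^2=\Delta w^2\ne0$. Thus $U^0$ is not a weak solution,
and $i)$ is proved.

Let $T_*$ be the time at which $\tau^0$ reaches $I_2'$. By Lemma
\ref{le:Explicit} and continuity, $U=U^0$ is the unique weak solution on
$[0,T_*]$. Since $V(\cdot,0)=0$, its energy is $\frac12\|\nabla w(t)\|^2$
for $t<T_*$. At $t=T_*$ we have $u=0$, and the energy is
$\frac12\|\nabla w(T_*)\|^2+\delta^2W(0)$. By \ref{W.b} the energy jumps
down, whereas \eqref{eq:EDB} would make it continuous. This proves $ii)$.
\qed

\begin{rem}\mbox{}
\begin{itemize}
\item[$i)$] For $t<T_*$, Lemma \ref{le:F} and \eqref{eq:null} give
\[
 \calE(U(t)+\phi)\ge\calE(U(t))-\langle\partial_tU(t),\phi\rangle-C_t\|\phi\|^2 .
\]
So $-\partial_tU$ is a bounded selection of the \textsc{Fr\'echet}
subdifferential of $\calE$ along a \textsc{Lipschitz} curve in $\rmL^2$ on
which the energy jumps. The chain rule assumed in \cite{BEM19} therefore
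fails for this smooth strongly polyconvex energy.
\item[$ii)$] Theorem \ref{th:Smooth} does not exclude weak solutions beyond
$T_*$ that violate \eqref{eq:EDB}. Whether \emph{smooth} polyconvex
densities always admit global weak solutions is not decided here, because
Lemma \ref{le:Reset} needs $p<2$. We have also not treated other boundary
conditions or small values of $m$.
\end{itemize}
\end{rem}

\appendix
\section{Appendix}

We prove the two inequalities that were used for the term $S$.

\begin{lem}\label{le:A1}
Let $1<p<2$, and let $\mathcal P$ be a smooth map between
\textsc{Euclid}ean spaces that is bounded with its first and second
derivatives. Then $\mathcal S=|\mathcal P|^p$ belongs to $\rmC^{1,p-1}$, and
\[
 \mathcal S(Y+X)\ge\mathcal S(Y)+\rmD\mathcal S(Y):X-C|X|^2 .
\]
If $\mathcal P(Y)=0$, then
$\rmD\mathcal S(Y+X):X\ge\frac12|\rmD\mathcal P(Y)X|^p-C|X|^2$.
\end{lem}

\begin{proof}
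The function $|\cdot|^p$ is convex, and its gradient is bounded and
$(p-1)$-\textsc{H\"older} continuous on the range of $\mathcal P$. Moreover,
\[
 |\mathcal P(Y+X)-\mathcal P(Y)-\rmD\mathcal P(Y)X|\le C\min\{|X|,|X|^2\}.
\]
This gives the regularity and the first inequality. If $\mathcal P(Y)=0$,
we apply that inequality at $Y+X$ with increment $-X$ and obtain
$\rmD\mathcal S(Y+X):X\ge|\mathcal P(Y+X)|^p-C|X|^2$. Finally,
$|\rmD\mathcal P(Y)X|^p\le2|\mathcal P(Y+X)|^p+C|X|^2$, because
$\min\{|X|,|X|^2\}^p\le|X|^2$.
\end{proof}

\begin{lem}[A \textsc{Korn}-type inequality]\label{le:A2}
Let $2d/(d+2)<p<2$. There is $C>0$ such that for all
$\bar w=\Phi_{\tau,y}$ with $|\tau|\le\frac12$,
\[
 \|\phi\|\le C\,\|\rmD P(\nabla\bar w)\nabla\phi\|_{\rmL^p}
\]
whenever $\phi\in\rmH^1(\TT^d;\CC^3)$ has mean zero and is orthogonal in
$\rmL^2$ to $\bar w$, $\partial_1\bar w$, and $\partial_2\bar w$.
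\end{lem}

\begin{proof}
The map $\rmD P(\nabla\bar w(x))$ is the orthogonal projection onto the
normal space of the cone $\mathcal M$. By scaling and translation we may
therefore take $\bar w=\Phi$. The tangent space at $\nabla\Phi(x)$ consists
of the matrices with rows
\[
 (b_0+\ii\,q_l\cdot b)\,\ii\,\ee^{\ii q_l\cdot x}q_l,\qquad l=1,2,3,
 \qquad\text{where }b_0\in\R,\ b\in\R^2 .
\]
If all rows are multiples of one real vector, then two of the three
coefficients vanish, and so $b_0=0$ and $b=0$. Thus the first-order
operator $\mathcal L\phi=\rmD P(\nabla\Phi)\nabla\phi$, which has smooth
coefficients, has an injective symbol. For such operators the standard
elliptic estimate, obtained from \textsc{Mikhlin}'s multiplier theorem by
freezing the coefficients, states that
\[
 \|\phi\|_{\mathrm W^{1,p}}\le C\big(\|\mathcal L\phi\|_{\rmL^p}+\|\phi\|_{\rmL^p}\big).
\]

Let $\mathcal L\phi=0$. Then $\nabla\phi$ has the above form with functions
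$b_0,b\in\rmL^p$. Since $\nabla\phi_l$ is parallel to $q_l$, the
\textsc{Fourier} coefficients of $\phi_l$ are supported on the line
$\R q_l$. The same then holds for $b_0$ and $q_l\cdot b$. Every nonzero
frequency lies outside at least two of the three lines, so $b_0$ and $b$
are constant. Hence the kernel of $\mathcal L$ is spanned by the constants,
$\Phi$, $\partial_1\Phi$, and $\partial_2\Phi$.

On the orthogonal complement of the kernel, the usual compactness argument
removes the term $\|\phi\|_{\rmL^p}$. The embedding
$\mathrm W^{1,p}\subset\rmL^2$ finishes the proof.
\end{proof}

\footnotesize
\begin{thebibliography}{BDDMS20}

\bibitem[Bal77]{Bal77} J.\,M.~Ball. Convexity conditions and existence
theorems in nonlinear elasticity. \emph{Arch. Rational Mech. Anal.} 63
(1977), 337--403.

\bibitem[BDDMS20]{BDDMS20} V.~B\"ogelein, B.~Dacorogna, F.~Duzaar,
P.~Marcellini, and C.~Scheven. Integral convexity and parabolic systems.
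\emph{SIAM J. Math. Anal.} 52 (2020), 1489--1525.

\bibitem[BEM19]{BEM19} A.~Bacho, E.~Emmrich, and A.~Mielke. An existence
result and evolutionary $\Gamma$-convergence for perturbed gradient
systems. \emph{J. Evol. Equ.} 19 (2019), 479--522. Section numbers refer to
the preprint of January 2018.

\bibitem[ESG05]{ESG05} L.\,C.~Evans, O.~Savin, and W.~Gangbo.
Diffeomorphisms and nonlinear heat flows. \emph{SIAM J. Math. Anal.} 37
(2005), 737--751.

\bibitem[GKY26]{GKY26} B.~Guo, S.~Kim, and B.~Yan. Irregular diffusions and
loss of regularity in polyconvex gradient flows. arXiv:2601.01035, 2026.

\bibitem[Hun01]{Hun01} N.~Hungerb\"uhler. Quasilinear parabolic systems in
divergence form with weak monotonicity. \emph{Duke Math. J.} 107 (2001),
497--520.

\bibitem[Mil74]{Mil74} K.~Miller. Nonunique continuation for uniformly
parabolic and elliptic equations in self-adjoint divergence form with
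H\"older continuous coefficients. \emph{Arch. Rational Mech. Anal.} 54
(1974), 105--117.

\bibitem[Mor52]{Mor52} C.\,B.~Morrey. Quasi-convexity and the lower
semicontinuity of multiple integrals. \emph{Pacific J. Math.} 2 (1952),
25--53.

\bibitem[MR\v S05]{MRS05} S.~M\"uller, M.\,O.~Rieger, and V.~\v Sver\'ak.
Parabolic systems with nowhere smooth solutions. \emph{Arch. Ration. Mech.
Anal.} 177 (2005), 1--20.

\bibitem[MRS13]{MRS13} A.~Mielke, R.~Rossi, and G.~Savar\'e. Nonsmooth
analysis of doubly nonlinear evolution equations. \emph{Calc. Var. Partial
Differential Equations} 46 (2013), 253--310.

\bibitem[RS06]{RosSav06} R.~Rossi and G.~Savar\'e. Gradient flows of non
convex functionals in Hilbert spaces and applications. \emph{ESAIM Control
Optim. Calc. Var.} 12 (2006), 564--614.

\bibitem[\v Sve92]{Sve92} V.~\v Sver\'ak. Rank-one convexity does not imply
quasiconvexity. \emph{Proc. Roy. Soc. Edinburgh Sect. A} 120 (1992),
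185--189.

\bibitem[\v Sve95]{Sve95} V.~\v Sver\'ak. Lower-semicontinuity of
variational integrals and compensated compactness. In \emph{Proceedings of
the International Congress of Mathematicians (Z\"urich, 1994)},
Birkh\"auser, 1995, 1153--1158.

\bibitem[Tao16]{Tao16} T.~Tao. Finite time blowup for an averaged
three-dimensional Navier--Stokes equation. \emph{J. Amer. Math. Soc.} 29
(2016), 601--674.

\bibitem[TZ07]{TanZha07} Q.~Tang and K.~Zhang. An evolutionary double-well
problem. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 24 (2007),
341--359.

\bibitem[Yab93]{Yab93} S.~Yablo. Paradox without self-reference.
\emph{Analysis} 53 (1993), 251--252.

\bibitem[Yan19]{Yan20} B.~Yan. Lipschitz solutions for the gradient flow of
polyconvex functionals. arXiv:1901.05989, 2019.

\end{thebibliography}

\end{document}
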